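\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Int}{int}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\begin{document}

\title{An aspherical torus complement in a standard $S^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smoothly embedded $(n-2)$-torus with aspherical complement in the standard $n$-sphere, for every $n\geq 5$ that is not congruent to $2$ modulo $4$. This answers a question of Martelli. In the excluded dimensions such a torus would contradict the Hopf--Thurston conjecture.
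\end{abstract}

\maketitle
\tableofcontents
\parskip=0.2cm
\parindent=0.0cm

\section{Introduction}

In 1957 C. Papakyriakopoulos proved that the complement of every knot in $S^3$ is aspherical (see \cite{papa}). The homotopy theory of a classical knot complement is therefore governed by its fundamental group, and much of knot theory rests on this fact. For knotted spheres in higher dimensions the situation is the opposite one. If $n\geq 4$ and the complement of a smooth $S^{n-2}\subset S^n$ is aspherical, then its fundamental group is $\Z$ (see \cite{dyer}, \cite{eckmann}).

Hyperbolic geometry suggests that the circle should be generalised to a torus instead. A cusped hyperbolic $n$-manifold is aspherical, and if its cusp sections are tori then it can be closed up by attaching copies of $T^{n-2}\times D^2$. The original manifold is the complement of a link of tori in this ``filling'', and the difficulty is to recognise the filling. In dimension four this has been done for a double cover of one of the manifolds of J. Ratcliffe and S. Tschantz \cite{ratcliffe}. D. Ivan\v si\'c showed that it is the complement of five tori in a homotopy sphere \cite{ivansic1}, and both he \cite{ivansic2} and H. Saratchandran \cite{sarat} proved that this sphere is standard. In the proof in \cite{sarat} the $2$-handles supplied by the filling cancel a few $1$-handles, these cancellations free further $2$-handles, and the process runs on through the whole manifold.

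Above dimension four no hyperbolic link complement in a sphere is known. B. Martelli asked whether one can at least have asphericity: is there, for some $n>4$, a link of $(n-2)$-tori in $S^n$ with aspherical complement (see \cite{martelli} Question 6)?

To answer this question we build the aspherical manifold first, out of copies of a fixed polyhedral piece, and we arrange that one filling sets off a chain of cancellations, which resembles the one in \cite{sarat}. For $n\geq5$ it is enough for the cancellations to take place in the fundamental group and in homology. Our piece is a hyperbolised simplex made from fibre surfaces of torus knots, and its copies are twisted around certain circles by the monodromies of these knots. The twisting removes the extra homology that hyperbolisation normally creates. The filling makes the circles null-homotopic, and the monodromy relations then kill the rest of the fundamental group. We obtain the following.

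\begin{thm*}[Theorem \ref{main}]
Let $n\geq 5$ with $n\not\equiv 2 \pmod 4$. The standard sphere $S^n$ contains a smooth submanifold $T$, diffeomorphic to the standard torus $T^{n-2}$, such that $S^n-T$ is aspherical.
\end{thm*}

Parallel copies of $T$ give links with aspherical complement and any number of components. The condition on $n$ is expected to be necessary. For $n\equiv 2\pmod 4$ we show in Proposition \ref{sign} that any such link would give a counterexample to the Hopf--Thurston conjecture, which predicts that $(-1)^{n/2}\chi\geq 0$ for closed aspherical $n$-manifolds. Our complements are not hyperbolic, and we do not settle the hyperbolic version of the question (\cite{martelli} Question 5).

The closest earlier results are four dimensional. Besides the links above, the recent preprint \cite{surface} constructs knotted surfaces of every positive genus in $S^4$ with aspherical complements. We know of no earlier example of a link of tori as in the question with $n\geq5$. Several of our tools are adapted from other work. The hyperbolised simplex is a variant of M. Gromov's ``product with an interval'' construction (see \cite{gromov} Sect.3.4 and \cite{davis}), and the device of protecting a subspace by collapsing it to a vertex comes from relative hyperbolisation \cite{djw}. The idea of making a space aspherical without changing its homology goes back to D. Kan and W. Thurston \cite{kan}. The four dimensional block that we use for even $n$ is a product of punctured tori modified by two torus surgeries. Such blocks appear in \cite{fps} and \cite{pinwheel}, and their asphericity is studied in \cite{baykur}.

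Apart from standard algebraic and PL topology, the proof uses the topological Poincar\'e conjecture in dimensions $n\geq5$ and the smoothing theory of \cite{ks}. We state what we need from these in Section \ref{moves}.

\section{The structure of the boundary and maps with aspherical fibres}\label{fibres}

This section explains the restriction on the dimension and introduces the maps along which we will hyperbolise.

For disconnected spaces the words ``aspherical'' and ``$\pi_1$-injective'' refer to each component. We make constant use of \emph{Whitehead's lemma}: a graph of aspherical spaces with $\pi_1$-injective attaching maps is aspherical, and its vertex spaces are $\pi_1$-injective in it (see \cite{hatcher} Thm.1B.11).

A \emph{tube} in an $n$-manifold is a copy of $T^{n-2}\times D^2$ with bicollared boundary. The \emph{exterior} of a disjoint family of tubes is the complement of their interiors. We call the family \emph{good} if the exterior is aspherical and has $\pi_1$-injective boundary. In a sphere the second condition follows from the first.

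\begin{prop}\label{sign}
Let $n\geq4$, and let $E$ be the exterior of a smooth link of $(n-2)$-tori in $S^n$. If $E$ is aspherical then $\partial E$ is $\pi_1$-injective, and the double of $E$ is a closed aspherical $n$-manifold of Euler characteristic $4$.
\end{prop}

\begin{proof}
The link has trivial normal bundle, so $\partial E$ consists of $(n-1)$-tori. The map $H_{n-1}(S^n,E)\to H_{n-2}(E)$ is injective, and each tube contributes a summand $H_{n-3}(T^{n-2})$ to its domain. So the image in $H_{n-2}(E)$ of the homology of each boundary torus has rank at least $n-2\geq2$. As $\pi_1E$ is torsion free, the fundamental group of this torus has image $\Z^r$ for some $r\leq n-1$, and its inclusion factors up to homotopy through $T^r$. Therefore $\binom{r}{n-2}\geq2$, which forces $r=n-1$. The double is aspherical by Whitehead's lemma, and $\chi(E)=\chi(S^n)$. For even $n$ the double thus has Euler characteristic $4$.
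\end{proof}

Here and in the statement, the value $4$ refers to even $n$; for odd $n$ the Euler characteristic is of course zero. When $n\equiv2\pmod4$ it has the sign forbidden by the Hopf--Thurston conjecture.

We now recall the local structure of a simplicial surjection $q:X\to B$ between finite complexes. Write $b_v$ for the barycentric coordinates on $B$. For a simplex $\sigma$ of $B$ let $\hat\sigma$ be its barycentre, let $F_\sigma=q^{-1}(\hat\sigma)$, and let $\St(\sigma)$ be the open set where $b_v>0$ for all $v\in\sigma$. Grouping the vertices of the simplex that carries a point $x\in X$ according to their images, we can write
\[ x=\sum_v b_v(q(x))\,x_v, \qquad x_v\in F_v, \]
where $x_v$ is defined and continuous on $q^{-1}\St(v)$. Averaging the $x_v$ over $v\in\sigma$ gives a deformation retraction $r_\sigma:q^{-1}\St(\sigma)\to F_\sigma$. The map
\[ m_\sigma:\sigma\times F_\sigma\to X,\qquad m_\sigma(b,e)=\sum_{v\in\sigma} b_v e_v, \]
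is a homeomorphism over the interior of $\sigma$. Thus $X$ is built by attaching the blocks $\sigma\times F_\sigma$ along $\partial\sigma\times F_\sigma$.

A PL surjection $q:X\to B$ of compact polyhedra is \emph{admissible} if its fibres are connected and aspherical, and each fibre has a neighbourhood $U$ such that all fibres contained in $U$ are $\pi_1$-injective in $U$. When $q$ is simplicial, the last condition says that all fibres over $\St(\sigma)$ are $\pi_1$-injective in $q^{-1}\St(\sigma)$, for every $\sigma$. Indeed, the maps $m_\tau$ move any of these fibres arbitrarily close to $F_\sigma$, and the preimages of small conical neighbourhoods of $\hat\sigma$ also deformation retract to $F_\sigma$. Products of admissible maps are admissible. So is the restriction of an admissible map to a subpolyhedron that is a union of fibres.

A \emph{circle structure} for $q$ consists of the following data:
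\begin{itemize}
\item finitely many open sets $O_\alpha\subset B$, each the complement of a subpolyhedron, which cover all but finitely many points of $B$ (these points and their fibres are called \emph{exceptional});
\item continuous maps $\theta_\alpha:q^{-1}(O_\alpha)\to\R/\Z$;
\item for each non-exceptional $b\in B$, a central element $h_b\in\pi_1q^{-1}(b)$ on which $\theta_\alpha$ has degree one whenever $b\in O_\alpha$.
\end{itemize}
The basic example is an oriented circle bundle with a family of local trivialisations. Finally, two loops are \emph{fibrewise homotopic} if they are freely homotopic through loops each of which lies in a single fibre.

\section{Elementary moves}\label{moves}

We will use three moves. The first protects a part of the manifold from hyperbolisation, the second turns a link into a knot, and the third makes the knot smooth.

The \textbf{first elementary move} collapses an aspherical subspace to a single fibre.

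\begin{lemma}\label{collapse}
Let $X=X_1\cup R$ be a union of compact subpolyhedra, and let $q:X_1\to B$ be admissible, with $X_1\cap R=q^{-1}(J)$ for a non-empty subpolyhedron $J$. Suppose that $R$ is connected and aspherical, and that the fibres over $J$ are $\pi_1$-injective in $R$. Then there is an admissible map $\bar q$ on $X$ which has $R$ as a fibre. Every other fibre is of the form $q^{-1}(C)$, where $C$ is a convex cell in an open simplex of $B$, and outside a prescribed neighbourhood of $J$ these cells are points. A circle structure for $q$ induces one for $\bar q$, with $R$ exceptional and with central elements chosen among the old ones.
\end{lemma}

\begin{proof}
Take a fine triangulation of $q$ in which $J$ is a full subcomplex and the sets $B-O_\alpha$ are subcomplexes. Let $\kappa$ be the simplicial map on the barycentric subdivision of $B$ that identifies all vertices in $J$. Put $\bar q=\kappa q$ on $X_1$ and extend it by a constant over $R$. A fibre of $\kappa$ other than $J$ is either a point or a set
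\[ C=\{t_0y+t_1\hat\sigma_1+\dots+t_s\hat\sigma_s : y\in J\cap\sigma_1\}, \]
where the $t_i>0$ are fixed and $\sigma_1<\dots<\sigma_s$ are not in $J$. Since $J\cap\sigma_1$ is a simplex, $C$ is a convex cell in the interior of $\sigma_s$.

The new fibre $q^{-1}(C)\cong C\times F_{\sigma_s}$ deformation retracts to an old one, so $q^{-1}\St(\sigma_s)$ is a neighbourhood of it as required for admissibility. For the fibre $R$ we use the union of $R$ with the sets $q^{-1}\St(v)$, $v\in J$. It deformation retracts to $R$ by shrinking the coordinates $b_v$ with $v\notin J$. This moves a fibre over the interior of $\sigma$ into a fibre over $J\cap\sigma$, staying inside $q^{-1}\St(J\cap\sigma)$, so the resulting map to $R$ is $\pi_1$-injective. Lastly, the sets $O_\alpha-J$ are unions of fibres of $\kappa$, and we restrict the circle structure to them.
\end{proof}

The \textbf{second elementary move} replaces a tube by the product of a torus and a knot exterior.

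\begin{lemma}\label{insert}
Let $Z$ be a closed simply connected topological manifold with the homology of $S^n$, and let $N_1,\dots,N_m$ be a good family of tubes with exterior $E$. For $j\geq2$ write $N_j=D^2\times S^1\times T^{n-3}$, and suppose that the loop $\mathrm{pt}\times S^1\times\mathrm{pt}\subset\partial N_j$ is null-homotopic in $E\cup N_1$. Then some closed simply connected manifold with the homology of $S^n$ contains a single good tube.
\end{lemma}

\begin{proof}
Let $C$ be the exterior of the trefoil. For $j\geq2$ replace $N_j$ by $C\times T^{n-3}$, matching the longitude of $C$ with $\partial D^2$ and its meridian with $S^1$. Call the result $Z'$. The tube $N_1$ is good in $Z'$ by Whitehead's lemma. The identification of boundaries extends to a homology equivalence $C\to D^2\times S^1$, so $Z'$ has the homology of $Z$. The meridian normally generates $\pi_1C$ and dies in $Z'$, hence so does all of $\pi_1C$. It follows that $\pi_1Z'$ is a quotient of $\pi_1(E\cup N_1)$ in which every $\partial D^2$ is trivial. It is therefore a quotient of $\pi_1Z=1$.
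\end{proof}

The \textbf{third elementary move} is cabling. We need the following facts, valid for $n\geq5$. A closed simply connected topological manifold with the homology of $S^n$ is homeomorphic to $S^n$ \cite{newman}. For a smooth $n$-manifold $U$ without boundary, concordance classes of smooth structures on $U$ correspond to $[U,\mathrm{TOP}/\mathrm O]$, naturally for smooth open embeddings, and $\mathrm{TOP}/\mathrm O$ is simply connected with finite homotopy groups (\cite{ks} Essay IV, Sect.10 and Essay V, Sect.5). A concordance on a neighbourhood of a closed subset extends to the whole manifold after the neighbourhood is shrunk, and concordant structures are diffeomorphic (\cite{ks} Essay I, Sect.4). The argument below is a version of the familiar proof that an exotic torus is finitely covered by the standard one.

\begin{lemma}\label{cable}
Let $n\geq5$. If a closed simply connected topological manifold $Z$ with the homology of $S^n$ contains a single good tube, then the standard $T^{n-2}$ embeds smoothly in the standard $S^n$ with aspherical complement.
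\end{lemma}

\begin{proof}
Give $Z$ the smooth structure coming from a homeomorphism with $S^n$. On the interior of the tube this structure has a class $\xi\in[T^{n-2},\mathrm{TOP}/\mathrm O]$. Multiplication by $m$ on $T^{n-2}$ acts on $H^i$ as multiplication by $m^i$. By obstruction theory it pulls $\xi$ back to the trivial class for a suitable $m\geq2$.

Using complex coordinates and a small $\epsilon>0$, define smooth embeddings of $T^{n-2}\times D^2$ in its interior by
\[ e_j(z_1,\dots,z_{n-2},w)=(z_1,\dots,z_j^m,\dots,z_{n-2},\tfrac12z_j+\epsilon w), \]
and put $e=e_1\circ\dots\circ e_{n-2}$. The exterior of the image of $e_j$ is a bundle over $T^{n-2}$ whose fibre is a disc with $m$ holes. It is aspherical with $\pi_1$-injective boundary, so the image of $e$ is again a good tube in $Z$. Up to homotopy $e$ is multiplication by $m$, so $e^*\xi$ is trivial. Hence the smooth structure of $Z$ is concordant, and so diffeomorphic, to one for which $e$ is a smooth embedding near $T^{n-2}\times0$.
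\end{proof}

\section{Hyperbolisation with monodromy}\label{hyp}

We now construct the fundamental piece, and then glue copies of it together along an admissible map.

Choose distinct primes $p_2,p_2',p_3,p_3',\dots$ and put $\nu_d=\prod_{j=2}^dp_jp_j'$. Let $W_d$ be the fibre surface of the $(p_d,p_d')$ torus knot, and let $\mu_d$ be its monodromy, taken to be the identity on a collar of $\partial W_d$. We use two properties of $\mu_d$. Since the open book is $S^3$, the group $\pi_1W_d$, based on the boundary, is normally generated by the elements $\gamma^{-1}\mu_d(\gamma)$. Also, the characteristic polynomial of $\mu_d$ on $H_1(W_d)$ is the cyclotomic polynomial of order $p_dp_d'$, which takes the value $1$ at $1$. So over any field its roots are $p_dp_d'$-th roots of unity different from $1$.

Let $\Delta^d$ be the simplex with vertices $0,\dots,d$ and barycentric coordinates $t_i$.

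\begin{lemma}\label{simplex}
For every $d\geq1$ there are a compact topological $d$-manifold $H=H^d$, a map $c:H\to\Delta^d$, and commuting homeomorphisms $\phi_0,\dots,\phi_d$ of $H$ with $c\phi_i=c$, having the following properties. We write $H_K=c^{-1}(K)$ and $\Phi=\phi_0\cdots\phi_d$.
\begin{enumerate}
\item $H$ is covered by homeomorphisms $\psi$ from open subsets of $H$ to open subsets of $\Delta^d$, such that $\psi(y)$ and $c(y)$ always lie in the same open face. In particular, for each face $\sigma$ the space $H_\sigma$ is a manifold with boundary $H_{\partial\sigma}$.
\item The map $c$ is a homeomorphism over the $1$-skeleton. Each $H_\sigma$ is connected and aspherical, and its boundary is aspherical and $\pi_1$-injective.
\item We have $\phi_0=\phi_1=\id$, and each $\phi_i$ is the identity near $c^{-1}\{t_i=0\}$.
\item Each group $\pi_1H_\sigma$, based at a vertex, is normally generated by the elements $\gamma^{-1}\Phi(\gamma)$.
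\item For every algebraically closed field $\K$ and every subcomplex $K$, the eigenvalues of $\Phi$ on the homology of $H_K$ with coefficients in $\K$ are $\nu_d$-th roots of unity, and $c$ maps the generalised $1$-eigenspace isomorphically onto the homology of $K$.
\end{enumerate}
\end{lemma}

We first draw some consequences of these properties. Let $f:X\to\Delta^d$ be simplicial, and consider the fibre product
\[ H(X)=\{(x,y)\in X\times H : f(x)=c(y)\}. \]
Write $x=\sum t_i(f(x))x_i$ as in Section \ref{fibres}. For $\psi$ as in (1), the formula $(x,y)\mapsto\sum t_i(\psi(y))x_i$ is a homeomorphism from an open subset of $H(X)$ to an open subset of $X$, and it keeps $x$ in its open simplex. So $H(X)$ is a manifold whenever $X$ is.

Call a complex $L$ \emph{coloured} if it comes with a simplicial map to $\Delta^d$ that is injective on each simplex. For a simplex $\sigma$ of $L$ we also write $H_\sigma$ for the corresponding face of $H$. The space $H(L)$ is built from the $1$-skeleton of $L$, which $\Phi$ fixes pointwise, by attaching the $H_\sigma$ along their boundaries. Attaching them one at a time gives three facts.
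\begin{itemize}
\item[(a)] By Whitehead's lemma, $H(L)$ is aspherical and $H(L')\subset H(L)$ is $\pi_1$-injective for every subcomplex $L'$.
\item[(b)] If $L$ is connected then so is $H(L)$. If $L$ is simply connected then the groups $\pi_1H_\sigma$ normally generate $\pi_1H(L)$, so (4) holds for $H(L)$.
\item[(c)] Property (5) holds for $H(L)\to L$. This follows from the Mayer--Vietoris sequence, since taking a generalised eigenspace is exact.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{simplex}]
Take $H^1=\Delta^1$. Suppose that $d\geq2$ and that $H^{d-1}$ has been constructed. Let $L$ be the barycentric subdivision of $\partial\Delta^d$, coloured by $\hat\tau\mapsto\dim\tau$, and put $Y=H^{d-1}(L)$. The reflection $\rho$ exchanging the vertices $0$ and $1$ of $\Delta^d$ preserves the colouring, so it acts on $Y$. Let $Y_+$ and $Y_0$ be the parts of $Y$ over the subcomplexes $L_+=\{t_0\geq t_1\}$ and $L_0=\{t_0=t_1\}$. Then $Y_+$ is a manifold with boundary $Y_0$, and $\rho$ identifies $Y$ with its double. Define
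\[ H^d=(Y_+\times[0,1])\cup(Y_0\times W_d), \]
where $(y,s)\in Y_0\times[0,1]$ is glued to $(y,w(s))$ and $w$ is a loop running once around $\partial W_d$. Near $Y_0\times W_d$ this space is the product of $Y_0$ with a surface, namely $W_d$ with an outer collar that has been slit along a radial arc. So $H^d$ is a manifold, and its boundary is the image of $Y_+\times\{0,1\}$, which we identify with $Y$.

Collapsing the complement of the collar gives a $\mu_d$-invariant map $W_d\to D^2$. Together with $Y\to L$ it maps $H^d$ to $(L_+\times[0,1])\cup(L_0\times D^2)$, a contractible manifold with boundary $L$. We define $c$ by composing with a map to $\Delta^d$ that is the identity on $L$ and sends interior to interior. Property (1) follows from the local homeomorphisms between $Y$ and $L$, extended over collars.

\emph{The homeomorphisms and property (3).} For $2\leq j\leq d-1$ the homeomorphism $\phi_j$ of $H^{d-1}$ acts on $Y$. Its support lies over the disjoint union of the open stars $\St(\hat\tau)$ with $\dim\tau=j$. Let $\phi_\tau$ agree with it over $\St(\hat\tau)$ and be the identity elsewhere. The $\phi_\tau$ all commute. Let $\phi_i^Y$ be the product of those $\phi_\tau$ for which $i$ is the largest vertex of $\tau$. Since $\dim\tau\geq2$, this vertex is at least $2$. Hence $\phi^Y_0=\phi^Y_1=\id$, and every $\phi_i^Y$ commutes with $\rho$. The support of $\phi_i^Y$ lies over $\{t_i>0\}$. Now let the new $\phi_i$ be $\phi_i^Y\times\id$ on both pieces of $H^d$, except that $\phi_d$ is $\phi_d^Y\times\mu_d$ on the second piece. These maps commute and preserve $c$. The support of $\phi_i$ meets $Y$ only in that of $\phi_i^Y$, which proves (3). The new $\Phi$ restricts to the old one on $Y$.

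By (a), (b) and (c), properties (2), (4) and (5) hold over $\partial\Delta^d$. It remains to check them for $H^d$ itself.

\emph{Property (2).} For $d=2$ we have a connected surface of positive genus with one boundary circle. For $d\geq3$ the space $Y_0$ is connected, and $G_0=\pi_1Y_0$ injects in $G_+=\pi_1Y_+$ by (a). So $H^d$ is aspherical, with group
\[ G_+*_{G_0}(G_0\times\pi_1W_d). \]
The two factors of $\pi_1Y=G_+*_{G_0}G_+$ are mapped to $G_+$ and $w^{-1}G_+w$. As $w\neq1$ in $\pi_1W_d$, reduced words go to reduced words, and $Y$ is $\pi_1$-injective.

\emph{Property (4).} The group $\pi_1H^d$ is normally generated by $\pi_1Y_+$ and the groups $\pi_1(v\times W_d)$ for vertices $v$ of $L_0$. The relations $\gamma=\Phi(\gamma)$ kill the first by (b). They kill the others because $\Phi$ acts on $v\times W_d$ as $\mu_d$.

\emph{Property (5).} It holds for $Y_+\times[0,1]$ and $Y_0\times[0,1]$ by (c). The homology of $Y_0\times W_d$ is the sum of $H_*(Y_0)$ and $H_*(Y_0)\otimes H_1(W_d)$. An eigenvalue on the second summand is the product of a $\nu_{d-1}$-th root of unity and a $p_dp_d'$-th root of unity other than $1$. It cannot equal $1$, since $\nu_{d-1}$ and $p_dp_d'$ are coprime. So (5) holds for $Y_0\times W_d\to L_0\times D^2$, and the Mayer--Vietoris sequence finishes the proof.
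\end{proof}

We can now carry out the gluing.

\begin{prop}\label{replace}
Let $X$ be a closed simply connected PL $n$-manifold, and let $q:X\to B$ be admissible with a circle structure. Let $R\subset X$ be a subpolyhedron and $N$ a disjoint union of PL tubes in its interior. Suppose that $X_0=X-\Int N$ and $R_0=R-\Int N$ are unions of fibres, and that:
\begin{itemize}
\item[(i)] $R_0$ is connected and aspherical, and $\partial N$ and all fibres contained in $R_0$ are $\pi_1$-injective in $R_0$;
\item[(ii)] each $h_b$ is a product of loops in $q^{-1}(b)$, each of which is fibrewise homotopic to a loop that lies in $R$ and is null-homotopic there.
\end{itemize}
Then there is a closed simply connected topological $n$-manifold $Z$, with the integral homology of $X$, which contains $R$ and in which the family $N$ is good.
\end{prop}

\begin{proof}
Apply the first elementary move to $R_0\subset X_0$, and extend the resulting map over $N$ by a constant. We keep the name $q:X\to B$. Now $q|X_0$ is admissible, $R$ is a single exceptional fibre, and each $h_b$ is a product of loops that are fibrewise homotopic to constant loops.

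\emph{Construction of $Z$.} Triangulate $q$ so that $N$, the exceptional points and the sets $B-O_\alpha$ are subcomplexes. Pass to the barycentric subdivision of $B$, coloured by dimension, and subdivide $X$ so that $q$ stays simplicial. Exceptional points have colour $0$. Let $f:X\to\Delta^d$ be the composite of $q$ with the colouring, and put $f_i=t_i\circ f$.

For each vertex $v$ of colour $i\geq2$ choose $\alpha$ with $v\in O_\alpha$. Then $\St(v)\subset O_\alpha$, and we set $\theta_i(x)=\theta_\alpha(x_v)$ on $q^{-1}\St(v)$. This defines $\theta_i:\{f_i>0\}\to\R/\Z$. If $\sigma$ has positive dimension, then $\theta_i$ has degree one on $h_{\hat\sigma}$ for every colour $i\geq2$ of $\sigma$.

By (3) there is $\epsilon>0$ such that each $\phi_i$ is the identity on $c^{-1}\{t_i<\epsilon\}$. Cover $X$ by open sets $U$ such that, for each $i\geq2$, either $f_i<\epsilon$ on $U$, or $f_i>0$ on $U$ and $\theta_i$ has a chosen lift $\theta_i^U:U\to\R$. Take the parts of $H(X)$ over the sets $U$, and glue them over $U\cap U'$ by
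\[ (x,y)\longmapsto\Big(x,\ \prod_i\phi_i^{\,\theta_i^U(x)-\theta_i^{U'}(x)}(y)\Big). \]
The $i$-th factor is omitted if one of the two lifts is absent. In that case $\phi_i$ fixes $y$, so the cocycle condition holds. We obtain a space $Z$ with a map $g:Z\to X$ which, locally over $X$, is $H(X)\to X$. In particular $Z$ is a closed $n$-manifold. By (2), $g$ is a homeomorphism over the preimage $X^1$ of the $1$-skeleton of $B$. We regard $R\subset X^1$ as subspaces of $Z$.

For a simplex $\sigma$ of positive dimension let $P_\sigma$ be the pullback of $g$ along $m_\sigma$. We have $\theta_i(m_\sigma(b,e))=\theta_i(e)$ wherever the left side is defined. So $P_\sigma$ is a bundle over $F_\sigma$ with fibre $H_\sigma$ and monodromy in the group generated by the $\phi_i$. Those $\phi_i$ for which $i$ is not a colour of $\sigma$ are trivial on $H_\sigma$. Hence \emph{the monodromy along $h_{\hat\sigma}$ is $\Phi^{\pm1}$}, the sign being a matter of convention. Let $\partial P_\sigma$ be the subbundle with fibre $\partial H_\sigma$. Then $Z$ is built from the vertex fibres by attaching the blocks $P_\sigma$ along $\partial P_\sigma$.

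\emph{The exterior is aspherical.} For a subcomplex $K\subset B$ put $X_K=q^{-1}(K)\cap X_0$ and $Z_K=g^{-1}(X_K)$. The spaces $P_\sigma$ and $\partial P_\sigma$ are aspherical, and the second is $\pi_1$-injective in the first, by (2). We claim that the attaching map $\partial P_\sigma\to Z_{\partial\sigma}$ is also $\pi_1$-injective.

For an edge this is admissibility, so let $\dim\sigma\geq2$. The closed simplex $\sigma$ lies in an open star of the unsubdivided triangulation. Hence all fibres of $X_\sigma\to\sigma$ are $\pi_1$-injective in $X_\sigma$. A loop in $\partial P_\sigma$ that dies in $Z_{\partial\sigma}$ therefore has trivial image in $\pi_1F_\sigma$, and can be homotoped into a fibre $\partial H_\sigma$. It suffices to show that this fibre is $\pi_1$-injective in $Z_{\partial\sigma}$.

Let $\widetilde X_\sigma$ be the universal cover of $X_\sigma$. For a colour $i\geq2$ of $\sigma$, the set $X_\sigma\cap\{f_i>0\}$ deformation retracts to a vertex fibre. So its preimage in $\widetilde X_\sigma$ has simply connected components, and $\theta_i$ lifts to $\R$ there. These lifts identify the pullback of $Z_\sigma$ to $\widetilde X_\sigma$ with the untwisted fibre product $H(\widetilde X_\sigma)$. Its part over $\partial\sigma$ is a covering space of $Z_{\partial\sigma}$, and it has a projection to $\partial H_\sigma$. Our fibre lifts to this covering, because $m_\sigma(\,\cdot\,,e)$ lifts to $\widetilde X_\sigma$. The lift followed by the projection is a product of powers of the $\phi_i$, hence a homeomorphism of $\partial H_\sigma$. This proves the claim.

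Induction on the number of simplices, using Whitehead's lemma, now shows that each $Z_K$ is aspherical and that $Z_{K'}\subset Z_K$ is $\pi_1$-injective for $K'\subset K$. In particular the exterior $Z_B$ of $N$ is aspherical, and $R_0$ is $\pi_1$-injective in it. By (i) the family $N$ is good.

\emph{The homology is unchanged.} Fix an algebraically closed field $\K$ and a simplex $\sigma$ of positive dimension. Write $H_*(H_\sigma,\partial H_\sigma;\K)=M_1\oplus M'$, where $M_1$ is the generalised $1$-eigenspace of $\Phi$ and $M'$ is the sum of the other generalised eigenspaces. Both summands are invariant under the monodromy, and $c$ identifies $M_1$ with $H_*(\sigma,\partial\sigma;\K)$ by (5). The central element $h=h_{\hat\sigma}$ acts as the identity on the group homology $H_*(\pi_1F_\sigma;M')$, while $h-1$ is invertible on $M'$. So this homology vanishes. Since $F_\sigma$ is aspherical, the Serre spectral sequence shows that
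\[ (P_\sigma,\partial P_\sigma)\to(\sigma,\partial\sigma)\times F_\sigma \]
is an isomorphism on homology over $\K$. Attaching blocks one at a time, we find that $g$ is one as well. This holds for every $\K$, so $g$ is an integral homology equivalence.

\emph{The fundamental group cancels.} Let $\gamma$ be a loop in the fibre over $b\in B$, and choose a vertex $v$ with $b\in\St(v)$. The free homotopy class of $r_v\gamma$ in $X^1$ does not depend on $v$, since two choices $v,v'$ are joined by the homotopy $(1-s)r_v\gamma+sr_{v'}\gamma$. As $r_v$ is continuous on $q^{-1}\St(v)$, the class is unchanged by fibrewise homotopies of $\gamma$. It follows that $r_v(h_{\hat\sigma})$ is null-homotopic in $X^1$ for every $\sigma$ of positive dimension and every $v\in\sigma$.

The vertex $v\in H_\sigma$ is fixed by the monodromy. It gives a section of $P_\sigma$, which is mapped to $Z$ by $r_v$. In $\pi_1P_\sigma$, conjugation by the lift of $h_{\hat\sigma}$ to this section acts on $\pi_1H_\sigma$ as $\Phi^{\pm1}$. This lift dies in $Z$, so by (4) the whole of $\pi_1H_\sigma$ dies in $Z$.

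The manifold $Z$ is obtained from $X^1$ by attaching the $P_\sigma$ with $\dim\sigma\geq2$, along connected subspaces that contain these sections. By van Kampen's theorem $\pi_1X^1\to\pi_1Z$ is therefore onto. Likewise $X$ is obtained from $X^1$ by attaching the blocks $\sigma\times F_\sigma$. Since $X$ is simply connected, $\pi_1X^1$ is normally generated by the loops $m_\sigma(\partial\sigma\times\mathrm{pt})$ with $\dim\sigma=2$. In $Z$ such a loop is the boundary of a fibre $H_\sigma$, so it is trivial. Hence $\pi_1Z=1$.
\end{proof}

\section{The explicit examples}\label{examples}

It remains to find data for Proposition \ref{replace}. In each case $R$ will consist of null-homotopies of the loops $h_b$, together with tubes that pierce them.

All of our tubes come from one local model. For $j\geq1$ embed $T^j$ as a PL hypersurface in $\R^{j+1}$. Choose a line meeting it transversely in a non-empty set, and a bicollar that meets the line in collar intervals. Multiplying by an interval gives a tube
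\begin{equation}\label{model}
T^j\times D^2\subset\R^{j+2}
\end{equation}
whose intersection with a plane $\R^2$ is a union of at least two discs $\mathrm{pt}\times D^2$. We call $T^j\times\frac12D^2$ its \emph{inner tube}.

\subsection*{Odd dimensions}
Let $n\geq5$ be odd, and let $q:X=S^n\to\CP^{(n-1)/2}$ be the Hopf bundle, regarded as a PL bundle. It is admissible, and trivialisations over open stars give a circle structure in which $h_b$ is the fibre. Place the model \eqref{model}, with $j=n-3$, in a small chart of the base in which $\CP^1$ is the plane $\R^2$. Let $R$ be the preimage of the union of $\CP^1$ and this tube, and let $N\cong T^{n-2}\times D^2$ be the preimage of the inner tube.

The space $R_0$ is a circle bundle. Its base is obtained from $T^{n-3}\times(\text{annulus})$ by attaching a sphere with at least two holes along meridians. This base is aspherical by Whitehead's lemma, and the boundary of the inner tube is $\pi_1$-injective in it. Condition (i) follows. Condition (ii) holds because all Hopf fibres are fibrewise homotopic and $R$ contains $q^{-1}(\CP^1)=S^3$. So Proposition \ref{replace} gives a simply connected homology $n$-sphere with a single good tube.

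\subsection*{A contractible $4$-manifold}
An even dimensional sphere has non-zero Euler characteristic, and this must be carried by exceptional fibres. We make them out of the following block.

Let $\Sigma$ be a torus with one boundary circle, with standard generators $a,b$ based on $\partial\Sigma$. Let $P$ be a pair of pants. Gluing two boundary circles $s_0,s_1$ of $P$ gives a second one-holed torus $\Sigma'$. Let $t\subset\Sigma'$ be a simple closed curve crossing the glued circle once. Let $\tau$ be the Dehn twist of $\Sigma$ with $a\mapsto ab$ and $b\mapsto b$. Let $u:\Sigma\to S^1$ be equal to $1$ near $\partial\Sigma$ and have degrees $0,1$ on $a,b$. Define $A$ by gluing $\Sigma\times s_0$ to $\Sigma\times s_1$ in $\Sigma\times P$ via
\[ (x,z)\longmapsto(\tau(x),u(x)z). \]
This map is the identity near $\partial\Sigma\times S^1$, so $\partial A=(\Sigma\times\partial\Sigma')\cup(\partial\Sigma\times\Sigma')$. By Whitehead's lemma $A$ is aspherical, and $\Sigma\times P$ is $\pi_1$-injective in it. So the corner torus $\partial\Sigma\times\partial\Sigma'$ is $\pi_1$-injective too. We have $\chi(A)=1$. The group $\pi_1A$ is generated by $a,b,s_0,s_1,t$, and these satisfy
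\begin{equation}\label{relations}
tat^{-1}=ab,\qquad tbt^{-1}=bs_1,\qquad ts_0t^{-1}=s_1.
\end{equation}

Let $\Gamma$ be the cobordism from $\Sigma$ to a disc obtained by attaching a three dimensional $2$-handle along $a$. Choose a PL height function $\lambda:\Gamma\to[0,1]$ with $\lambda^{-1}(0)=\Sigma$, which is the projection on the vertical boundary $\partial\Sigma\times[0,1]$ and on $\lambda^{-1}[\frac12,1]=D^2\times[\frac12,1]$. Define $\Gamma'$ in the same way from $\Sigma'$ and $t$. Put
\[ V=(\Gamma\times\partial\Sigma')\ \cup\ (\partial\Sigma\times\partial\Sigma'\times[0,1]^2)\ \cup\ (\partial\Sigma\times\Gamma'), \]
where the vertical boundaries of the outer pieces are glued to the middle piece over two opposite sides of the square. The heights combine to a function $\lambda:V\to[0,1]$. The level $\lambda^{-1}(0)$ is $\partial A$ with its corner thickened, and the levels from $\frac12$ to $1$ are $3$-spheres. Set $D=A\cup V$.

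Up to homotopy $D$ is obtained from $A$ by attaching two solid tori, which kill $a$ and $t$. The relations \eqref{relations} then kill $b$, $s_1$ and $s_0$ in turn. So $D$ is simply connected, it has connected boundary, and $\chi(D)=1$. By duality $H_3(D)=0$ and $H_2(D)$ is free, hence zero. Thus \emph{$D$ is contractible}.

Next we define an admissible map on $D$. Triangulate $\Gamma$ so that $\lambda$ is affine on simplices. The first elementary move, applied to the identity of $\Gamma$, gives a map $\kappa$ collapsing the vertical boundary. The fibres of $(\kappa,\lambda)$ are the circles $\partial\Sigma\times\{s\}$ and convex cells. We use this map on $\Gamma\times\partial\Sigma'$, its analogue on $\partial\Sigma\times\Gamma'$, and the projection to the square on the middle piece. The three maps fit together on $V$. Their fibres and our choice of central elements are as follows.

\begin{center}
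\begin{tabular}{|l|l|l|}
\hline
Position in $V$ & Fibre & Central element \\ \hline
first piece, away from the middle one & $\text{cell}\times\partial\Sigma'$ & $[\partial\Sigma']$ \\ \hline
middle piece & $\partial\Sigma\times\partial\Sigma'$ & $[\partial\Sigma][\partial\Sigma']$ \\ \hline
third piece, away from the middle one & $\partial\Sigma\times\text{cell}$ & $[\partial\Sigma]$ \\ \hline
\end{tabular}
\end{center}

The projection to $\partial\Sigma$ is defined off the first piece, and the projection to $\partial\Sigma'$ is defined off the third. These two maps and the elements in the table form a circle structure. Both projections extend to a neighbourhood of the middle piece, and they detect the fundamental group of every fibre. So the map on $V$ is admissible.

The fibres in $\partial A$ are $\pi_1$-injective in $A$, because the corner torus is. The first elementary move therefore gives an admissible map $q_D$ on $D$ with a circle structure whose only exceptional fibre is $A$. We carry out all the collapses in small neighbourhoods. Then the levels of $\lambda$ in $[\frac12,1]$ remain unions of fibres, and the cells in the table are points near the centres of the level discs of height $\frac34$ in $\Gamma$ and $\Gamma'$.

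\subsection*{Dimensions divisible by four}
Let $n=4k$ with $k\geq2$, write $D^{\times k}$ for the product of $k$ copies of $D$, and put
\[ X=\partial(D^{\times k}\times[0,1]). \]
This is the double of a compact contractible manifold, so it is a simply connected homology $n$-sphere. It is a union of fibres of $q_D\times\dots\times q_D\times\id$, and we let $q$ be the restriction of this map. It is admissible. We pull back the open sets and circle-valued maps from each of the $k$ factors, and we take $h_b$ to be the product of the central elements of those factors of the fibre that differ from $A$. This is a circle structure, whose exceptional fibres are $A^k\times\{0\}$ and $A^k\times\{1\}$.

Each $h_b$ is a product of loops that run around $\partial\Sigma$ or $\partial\Sigma'$ in one factor and are constant in the others. There are $2k$ types of such loops, and any two loops of the same type are fibrewise homotopic in $X$. To see this, move the non-constant factor into $\partial D$, after which all the remaining coordinates can be varied freely.

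Let $M=\lambda^{-1}(\frac34)\cong S^3$, and let $T_*\subset M$ be the torus fibre halfway across the middle piece. It splits $M$ into two solid tori, with meridians $\partial\Sigma$ and $\partial\Sigma'$. Consider the union of fibres
\[ Q=\bigcup_{l=1}^k T_*^{\,l-1}\times M\times T_*^{\,k-l}\ \subset\ D^{\times k}\times\{0\}. \]
It consists of the torus $T_*^k=T^{2k}$ with $2k$ pieces $\delta_i\times T^{2k-1}$ attached, where $\delta_i$ is a disc bounded by the $i$-th coordinate circle. Near the fibre over the centre of $\delta_i$, the map $q$ is the projection $\R^{2k+1}\times T^{2k-1}\to\R^{2k+1}$, and $Q$ is the preimage of a plane. Place the model \eqref{model}, with $j=2k-1$, in each of these $2k$ disjoint charts. Let $R$ be the union of $Q$ with the preimages of the tubes, and let $N_i\cong T^{n-2}\times D^2$ be the preimages of the inner tubes.

The space $R_0$ is a connected graph of spaces. Its vertex spaces are $T^{2k}$, the products of $T^{2k-1}$ with the punctured discs $\delta_i$, and outer collars of the $\partial N_i$. Its edge spaces are $2k$-tori, and they are $\pi_1$-injective on both sides. Each fibre in $R_0$, and each $\partial N_i$, is $\pi_1$-injective in a vertex space. So Whitehead's lemma gives (i). Each of the $2k$ types of loops has a representative $\partial\delta_i$, which is null-homotopic in $Q$. This gives (ii).

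Proposition \ref{replace} now produces a simply connected homology $n$-sphere that contains $R$, and in which $N_1,\dots,N_{2k}$ is a good family. For $i\geq2$ the first coordinate circle is a factor of the core of $N_i$. Its copy on $\partial N_i$ is homotopic in $R_0$ to $\partial\delta_1$, which bounds a disc in $R_0\cup N_1$. The second elementary move therefore leaves us with a single good tube.

For odd $n$ and for $n$ divisible by four we have now found a closed simply connected homology $n$-sphere containing a single good tube. The third elementary move completes the proof of our result.

\begin{thm}\label{main}
Let $n\geq 5$ with $n\not\equiv 2 \pmod 4$. The standard sphere $S^n$ contains a smooth submanifold $T$, diffeomorphic to the standard torus $T^{n-2}$, such that $S^n-T$ is aspherical.
\end{thm}

\begin{thebibliography}{99}
\parskip=0cm
\bibitem{baykur} R. \.I. Baykur, \emph{Exotic $S^2\times S^2$ candidates that are just fake}, arXiv:2610.04634.
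\bibitem{davis} M. Davis and T. Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. 34 (1991).
\bibitem{djw} M. Davis, T. Januszkiewicz and S. Weinberger, \emph{Relative hyperbolization and aspherical bordisms}, J. Differential Geom. 58 (2001).
\bibitem{dyer} E. Dyer and A. Vasquez, \emph{The sphericity of higher dimensional knots}, Canad. J. Math. 25 (1973).
\bibitem{eckmann} B. Eckmann, \emph{Aspherical manifolds and higher-dimensional knots}, Comment. Math. Helv. 51 (1976).
\bibitem{fps} R. Fintushel, B. D. Park and R. Stern, \emph{Reverse engineering small $4$-manifolds}, Algebr. Geom. Topol. 7 (2007).
\bibitem{pinwheel} R. Fintushel and R. Stern, \emph{Pinwheels and nullhomologous surgery on $4$-manifolds with $b^+=1$}, Algebr. Geom. Topol. 11 (2011).
\bibitem{gromov} M. Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987.
\bibitem{hatcher} A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.
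\bibitem{ivansic1} D. Ivan\v si\'c, \emph{Hyperbolic structure on a complement of tori in the $4$-sphere}, Adv. Geom. 4 (2004).
\bibitem{ivansic2} D. Ivan\v si\'c, \emph{A topological $4$-sphere that is standard}, Adv. Geom. 12 (2012).
\bibitem{kan} D. Kan and W. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology 15 (1976).
\bibitem{ks} R. Kirby and L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.
\bibitem{martelli} B. Martelli, \emph{Five tori in $S^4$}, arXiv:2401.03460.
\bibitem{newman} M. H. A. Newman, \emph{The engulfing theorem for topological manifolds}, Ann. of Math. 84 (1966).
\bibitem{papa} C. Papakyriakopoulos, \emph{On Dehn's lemma and the asphericity of knots}, Ann. of Math. 66 (1957).
\bibitem{ratcliffe} J. Ratcliffe and S. Tschantz, \emph{The volume spectrum of hyperbolic $4$-manifolds}, Experiment. Math. 9 (2000).
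\bibitem{sarat} H. Saratchandran, \emph{A four dimensional hyperbolic link complement in a standard $S^4$}, arXiv:1503.07778.
\bibitem{surface} \emph{Surface knots in $S^4$ with aspherical complements}, preprint, arXiv:2612.07915.
\end{thebibliography}

\end{document}
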